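\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cmax}{C_{\mathsf{max}}}
\newcommand{\Prec}{\mathsf{prec}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\title{Polylogarithmic Hardness of Scheduling With a Uniform\\
Communication Delay and on Related Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

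\begin{document}
\maketitle

\begin{abstract}
We consider two makespan problems for jobs with precedence constraints. In the
first, the machines are identical and a single communication delay separates
dependent jobs that run on different machines. In the second, there are no
delays but the machines have different speeds. Both have polylogarithmic
approximation algorithms, and the list of ten open problems of Schuurman and
Woeginger asks whether they have constant factor ones. We show that neither
does, unless NP has quasi-polynomial time algorithms. The hardness factors are
$(\log n)^{1/4-\epsilon}$ for the uniform delay problem with $n$ unit jobs, and
$(\log m)^{1/4-\epsilon}$ for $m$ related machines.

Both results come from a gap theorem for layered graphs, which is a quantitative
form of a hypothesis of Bazzi and Norouzi-Fard. The same theorem gives the
hardness of unit-length unique machine scheduling with few machines that Davies
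et al.\ conjectured, with exponent $1/4$ in place of $1$ and under
quasi-polynomial time reductions.
\end{abstract}

\section{Introduction}

We study two classical models for scheduling jobs with precedence constraints.
In both, there are $n$ jobs with lengths $p_j$ and a partial order $\prec$. Jobs
run without preemption, and if $j\prec j'$ then $j'$ may start only after $j$
has finished. The goal is to minimize the makespan.

In the \emph{uniform communication delay} problem
$\mathsf{P}\mid\Prec,c\mid\Cmax$, the machines are identical. If $j\prec j'$ run
on different machines, then $j'$ must wait a further $c$ time units, where the
number $c$ is part of the input. The version with unlimited machines is written
$\mathsf{P}\infty\mid\Prec,c\mid\Cmax$. In the \emph{related machines} problem
$\mathsf{Q}\mid\Prec\mid\Cmax$, there are no delays, but the $m$ machines have
speeds $s_i$, and job $j$ takes time $p_j/s_i$ on machine $i$.

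Whether these problems admit constant factor approximations is asked in the
surveys of Schuurman and Woeginger~\cite{SW99} and Bansal~\cite{Ban17}. Davies,
Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang~\cite{DKR22} proved logarithmic
hardness when each pair of jobs has its own delay. Their reduction mixes zero
delays with huge ones, so it does not apply to a single delay. For related
machines they obtained polylogarithmic hardness from a conjecture. We answer
both questions under the standard assumption
\begin{equation}\label{eq:assume}
\mathsf{NP}\not\subseteq\mathsf{DTIME}\bigl(n^{(\log n)^{O(1)}}\bigr).
\end{equation}

\begin{theorem}\label{thm:delay}
Assume \eqref{eq:assume}. For every $\epsilon>0$, the problem
$\mathsf{P}\infty\mid\Prec,c,p_j=1\mid\Cmax$ has no polynomial time
$(\log n)^{1/4-\epsilon}$ approximation algorithm. The same holds for
$\mathsf{P}\mid\Prec,c,p_j=1\mid\Cmax$.
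\end{theorem}

\begin{theorem}\label{thm:related}
Assume \eqref{eq:assume}. For every $\epsilon>0$, the problem
$\mathsf{Q}\mid\Prec\mid\Cmax$ has no polynomial time
$(\log m)^{1/4-\epsilon}$ approximation algorithm.
\end{theorem}

The conjecture in~\cite{DKR22} concerns Unique Machine Precedence constraints
Scheduling (UMPS), where each job can run on only one prescribed machine. It
states that UMPS with unit jobs and polylogarithmically many machines is NP-hard
to approximate within $(\log n)^{1-\epsilon}$. We prove the following version.

\begin{theorem}\label{thm:umps}
Assume \eqref{eq:assume}. For every $\epsilon>0$, UMPS with $n$ unit jobs and
$m\le\log n$ machines has no polynomial time approximation algorithm with ratio
$(\log n)^{1/4-\epsilon}$, and none with ratio $(1-\epsilon)m$.
\end{theorem}

The bound in terms of $m$ is tight, since any schedule that never leaves all
machines idle is an $m$-approximation.

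\subsection{Our Techniques}

All three theorems follow by short reductions from a gap problem on layered
graphs. In the YES case, the layers can be split into many small parts that can
be pipelined. In the NO case, any two large sets in consecutive layers are
joined by an arc.

The NO case is the difficult one. In a typical reduction from constraint
satisfaction, each job names the constraint it belongs to. A schedule can then
pipeline by these names without solving anything, and we must exclude every such
strategy. We proceed in three steps.

\begin{enumerate}
\item We build a family of subsets, called cells, of a set $Y$. In the NO case,
every subset of $Y$ of measure $p$ meets cells of total weight at least
$\sqrt p$. In the YES case, some subset of measure $p$ meets weight only
$\alpha<\sqrt p$. The ratio $\sqrt p/\alpha$ is a constant slightly above $1$,
and taking products raises it to any power.

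\item We turn such a family into a layered graph. A vertex holds a tuple of $T$
elements of $Y$ and a batch of random cells of total weight about $\sqrt T$. Its
predecessors arise by overwriting coordinates with elements of those cells. In
the NO case, the square root inequality is exactly the Hall condition needed to
steer a random tuple into any dense set. In the YES case, the number of
coordinates in the special subset fluctuates by $\sqrt{Tp}$, while one arc
typically raises it by only $\alpha\sqrt T$. The batches could themselves be
used for pipelining, so we mix them with an expander between layers.

\item We apply these steps twice. The first application gives a family with $p$
and $\alpha$ both close to $1/2$. The second then gives the exponent $1/4$.
\end{enumerate}

The first step builds on earlier ideas. Its guarantee is a variant of Khot's
quasi-random PCP~\cite{Kho06}, whose reduction takes subexponential time. From
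OpenAI's recent preprint on uniform sparsest cut~\cite{Ope26} we take the
encoding of a proof by matrix minors with tests along rank-one directions, the
exact correction of the proof on most directions, and the idea of amplifying
through conjunctions of rare events. We use no theorem of~\cite{Kho06}
or~\cite{Ope26}, and we prove the version we need in Section~\ref{sec:base}. That
proof also uses self-correction in the style of Rubinfeld and Sudan~\cite{RS96}
and a quadratic Hadamard encoding as in~\cite{ALM98}. The steering argument in
the second step is a coordinate-by-coordinate coupling in the spirit of
Marton~\cite{Mar96} and of Etesami, Mahloujifar and Mahmoody~\cite{EMM20}.

\subsection{A Brief History of the Two Problems}

\paragraph{Uniform communication delay.}
Polylogarithmic approximations were found by Davies et al.~\cite{DKR20} and
Maiti et al.~\cite{MRS20}. With unlimited machines and unit jobs, the known
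hardness factors were $7/6$ for $c=1$~\cite{HLV94} and $1+1/(c+4)$ for
$c\ge2$~\cite{GKMP08}.

\paragraph{Related machines.}
The ratio $O(\log m)$ of Chudak and Shmoys~\cite{CS99} and of Chekuri and
Bender~\cite{CB01} was improved to $O(\log m/\log\log m)$ by Li~\cite{Li17}.
Svensson~\cite{Sve11} proved hardness $2-\epsilon$, already for identical
machines, from a variant of the Unique Games Conjecture. Bazzi and
Norouzi-Fard~\cite{BN15} ruled out every constant under a new hypothesis on
$k$-partite graphs. The conclusion of Theorem~\ref{thm:related}, with an
unspecified exponent, was derived in~\cite{DKR22} from the UMPS conjecture.

\paragraph{Unique machines.}
Guruswami, Ren and Tang~\cite{GRT26} recently showed that unit-length UMPS is
NP-hard to approximate within any constant, and hard within $(\log n)^\gamma$
for some $\gamma>0$ under \eqref{eq:assume}. Their instances have machines for
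every vertex and edge of a hypergraph. The reduction to related machines is
exponential in the number of UMPS machines, so it cannot be applied to those
instances.

\subsection{Discussion and Open Problems}

Our results leave three questions open.
\begin{enumerate}
\item We do not determine the right exponents. In particular, we do not prove
the UMPS conjecture with its original exponent $1-\epsilon$.
\item Our reductions are deterministic but take quasi-polynomial time, so they
do not give NP-hardness.
\item The delay in Theorem~\ref{thm:delay} grows with $n$. We do not address how
the best ratio depends on a fixed delay $c$.
\end{enumerate}

\subsection{Organization}

Section~\ref{sec:layer} states the gap theorem for layered graphs and derives
Theorem~\ref{thm:umps}. Sections~\ref{sec:delay} and~\ref{sec:related} prove
Theorems~\ref{thm:delay} and~\ref{thm:related}. Sections~\ref{sec:amplify}
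and~\ref{sec:base} prove the gap theorem. Logarithms are base $2$.

\section{The Layer Splitting Problem}\label{sec:layer}

\begin{definition}
A \emph{$(K,N)$-layered graph} has layers $V_1,\dots,V_K$ of $N$ vertices each,
and every arc goes from some $V_i$ to $V_{i+1}$.
\begin{itemize}
\item It is \emph{$(R,\delta)$-splittable} if there is a map $g$ from its
vertices to $\{0,1\}^R$ such that $g(u)\le g(v)$ coordinatewise for every arc
$(u,v)$, and each value is taken by at most $(1+\delta)2^{-R}N$ vertices of each
layer.
\item It is \emph{$\delta$-dispersing} if, for all $A\subseteq V_i$ and
$A'\subseteq V_{i+1}$ with $|A|,|A'|\ge\delta N$, there is an arc from $A$ to
$A'$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:core}
Fix $\epsilon,\delta\in(0,1/2)$. Given a graph $G$ on $n$ vertices, with $n$
large, one can construct deterministically in time $n^{(\log n)^{O(1)}}$ a
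$(K,N)$-layered graph with $K\ge\log n$ and $2^K\le N\le2^{K^{4+\epsilon}}$ such
that the following hold for $R=\lceil3\log K\rceil$.
\begin{itemize}
\item (YES) If $G$ is $4$-colorable, the layered graph is
$(R,\delta)$-splittable.
\item (NO) Otherwise, the layered graph is $\delta$-dispersing.
\end{itemize}
\end{theorem}

In each application we turn this graph into a scheduling instance of size
$2^{O(K^{4+\epsilon})}$ with a gap of $K^{1-o(1)}$ between the two cases. We have
$(4+\epsilon)(1/4-\epsilon)<1$, and $4$-colorability is NP-complete. So under
\eqref{eq:assume} such a reduction rules out the ratio
$(\log(\text{size}))^{1/4-\epsilon}$.

Put $\nu=\lfloor(1+\delta)2^{-R}N\rfloor$. In the YES case, read $g(v)$ as a
binary number and define the \emph{round} of $v\in V_i$ to be $g(v)+i$. There are
at most $2^R+K$ rounds, every arc goes to a strictly later round, and each round
contains at most $\nu$ vertices of each layer. For the NO case we use an argument
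from~\cite{BN15,DKR22}.

\begin{lemma}\label{lem:sequential}
Give each vertex of a $\delta$-dispersing graph a start time and a later finish
time in $[0,C]$, so that $v$ does not start before $u$ finishes whenever $(u,v)$
is an arc. Suppose that, in any interval of length $\tau$, at most $\rho\tau$
vertices of any one layer both start and finish. Then
$C\ge(K-1)(1-2\delta)N/\rho$.
\end{lemma}

\begin{proof}
Let $\theta_i$ be the first time by which more than $(1-\delta)N$ vertices of
$V_i$ have finished. At least $\delta N$ vertices of $V_i$ finish at time
$\theta_i$ or later. Hence fewer than $\delta N$ vertices of $V_{i+1}$ start
before $\theta_i$. So more than $(1-2\delta)N$ vertices of $V_{i+1}$ start and
finish in $[\theta_i,\theta_{i+1}]$, which gives
$\theta_{i+1}-\theta_i\ge(1-2\delta)N/\rho$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:umps}]
Make each vertex of $V_i$ a unit job on machine $i$, and make the arcs precedence
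constraints. There are $K\le\log N$ machines. In the YES case, running the rounds
in order takes time at most $(2^R+K)\nu\le(1+2\delta)N$. In the NO case,
Lemma~\ref{lem:sequential} with $\rho=1$ gives makespan at least
$(K-1)(1-2\delta)N$. For small $\delta$ and large $K$, the ratio exceeds
$(1-\epsilon)K$.
\end{proof}

\section{Hardness of Scheduling With a Uniform Communication Delay}
\label{sec:delay}

We now prove Theorem~\ref{thm:delay}.

\step{Reduction}
Apply Theorem~\ref{thm:core} with $\delta=1/10$. Each vertex becomes a unit job,
and $\prec$ is the order generated by the arcs. Set $c=K\nu$. Since $2^R\ge K^3$,
we have $Kc\le2N/K\le\delta N$.

\step{Completeness}
For each $x\in\{0,1\}^R$, put the jobs of $g^{-1}(x)$ on one machine. There are
at most $c$ of them. If $x$ has Hamming weight $h$, run them in layer order
during $[2hc,(2h+1)c]$. If $u\prec v$ lie on different machines, then $g(v)$ has
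larger weight than $g(u)$, so the delay is respected. The makespan is at most
$(2R+1)c$, and $2^R$ machines suffice.

\step{Soundness}
We show that every schedule, on any number of machines, has makespan at least
$(K-1)c$. We may assume that the makespan is at most $\delta N$, so that each
machine runs at most $\delta N$ jobs.

Let $t_i$ be a median of the start times in $V_i$. Let $A$ be the set of jobs of
$V_i$ that start at or after $t_i$, and $A'$ the set of jobs of $V_{i+1}$ that
start at or before $t_{i+1}$. Both have size at least $N/2$.

Order the machines arbitrarily, and take the shortest prefix that runs at least
$\delta N$ jobs of $A$ or at least $\delta N$ jobs of $A'$. It runs fewer than
$2\delta N$ jobs of each set. The remaining machines therefore run at least
$\delta N$ jobs of each set. By the dispersing property, some arc from $A$ to
$A'$ joins two different machines. Hence $t_{i+1}\ge t_i+c$ for every $i$, as
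required.

\step{Parameter analysis}
There are $KN$ jobs, and the gap is $(K-1)/(2R+1)=\Omega(K/\log K)$. The gap is
the same with $2^R$ machines or with unlimited machines. This proves
Theorem~\ref{thm:delay}.

\section{Hardness of Scheduling With Precedence Constraints on Related Machines}
\label{sec:related}

We use the job replication of~\cite{BN15,DKR22}. The YES case has few rounds, so
the replication factor can be polynomial in $K$ rather than in $N$.

\step{Reduction}
Apply Theorem~\ref{thm:core} with $\delta=1/10$, and put $\kappa=K2^R$. For each
$i\in[K]$, class $i$ consists of $\nu\kappa^{2(K-i)}$ machines of speed
$\kappa^i$. Each vertex of $V_i$ becomes $\kappa^{2(K-i)}$ jobs of length
$\kappa^i$. For every arc $(u,v)$, all jobs of $u$ precede all jobs of $v$.

\step{Completeness}
Class $i$ can run the jobs of any $\nu$ vertices of $V_i$ in one time unit.
Running the rounds in order gives makespan at most $2^R+K\le2^{R+1}$.

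\step{Soundness}
We show that the makespan is at least $\kappa/4$. We may assume that it is less
than $\kappa$. Then no job from $V_i$ runs in a class below $i$, where it would
take time at least $\kappa$. The classes $j\ge i$ have total speed
\[
\sum_{j\ge i}\nu\kappa^{2K-j}\le2\nu\kappa^{2K-i},
\]
and each vertex of $V_i$ has total length $\kappa^{2K-i}$. Say that a vertex
starts when its first job starts and finishes when its last job finishes.
Lemma~\ref{lem:sequential} applies with $\rho=2\nu$. It gives makespan at least
$(K-1)(1-2\delta)N/(2\nu)\ge K2^R/4$.

\step{Parameter analysis}
The gap is at least $K/8$. The numbers of jobs and machines are at most
$KN\kappa^{2K}=2^{O(K^{4+\epsilon})}$. This proves Theorem~\ref{thm:related}.

\section{From Cover Systems to Layered Graphs}\label{sec:amplify}

\begin{definition}
A \emph{cover system} $\cS$ consists of a finite set $Y$ with uniform measure
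$\mu$, a nonempty list $\cC$ of subsets of $Y$ called \emph{cells}, and a
rational \emph{weight} $w>0$. Cells may repeat. For $B\subseteq Y$, let
\[
\omega(B)=w\cdot\Pr_{C\in\cC}[\,C\cap B\neq\emptyset\,].
\]
The system is \emph{expanding} if $\omega(B)\ge\sqrt{\mu(B)}$ for all $B$. A
\emph{$(p,\alpha)$-set} is a set $B$ with $p\le\mu(B)\le2/3$ and
$\omega(B)\le\alpha$.
\end{definition}

By repeating cells, a positive rational combination of such functions $\omega$ on
the same set $Y$ is again of this form. Our starting point is the following
constant gap, proved in Section~\ref{sec:base}.

\begin{theorem}\label{thm:base}
There are positive rational constants $p_0,\alpha_0,w_0$ with
$\alpha_0<\sqrt{p_0}$ and the following property. From a graph $G$ on $2^d$
vertices one can construct deterministically, in time $2^{O(d^4)}$, a cover
system of weight $w_0$. It has a $(p_0,\alpha_0)$-set if $G$ is $4$-colorable,
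and it is expanding otherwise.
\end{theorem}

\subsection{Two properties of expanding systems}

The power $\cS^t$ has ground set $Y^t$, cells $C_1\times\dots\times C_t$, and
weight $w^t$.

\begin{lemma}\label{lem:power}
If $\cS$ has a $(p,\alpha)$-set, then $\cS^t$ has a $(p^t,\alpha^t)$-set. If
$\cS$ is expanding, then so is $\cS^t$.
\end{lemma}

\begin{proof}
For the first claim, take the $t$-th power of the set. For the second, let
$f\ge0$ be a function on $Y$. Minkowski's inequality gives
\[
w\,\E_C\max_{y\in C}f(y)=\int_0^\infty\omega(\{f>\tau\})\,d\tau
\ge\int_0^\infty\sqrt{\mu(\{f>\tau\})}\,d\tau\ge\|f\|_2,
\]
where an empty maximum is $0$. Now let $B\subseteq Y\times Y^{t-1}$ have sections
$B_y$. By induction,
\[
\omega(B)=w\,\E_C\,\omega\Bigl(\bigcup_{y\in C}B_y\Bigr)
\ge w\,\E_C\max_{y\in C}\sqrt{\mu(B_y)}\ge\sqrt{\mu(B)}.\qedhere
\]
\end{proof}

A \emph{batch} is a sequence $\beta\in\cC^L$. For $s,s'\in Y^T$, we say that $s'$
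is \emph{reachable} from $(s,\beta)$ if the coordinates $j$ with $s'_j\neq s_j$
can be assigned to distinct positions of $\beta$ so that each such $s'_j$ lies in
its assigned cell.

\begin{lemma}\label{lem:steer}
Let $\cS$ be expanding and let $A\subseteq Y^T$ be nonempty. The fraction of
pairs $(s,\beta)\in Y^T\times\cC^L$ from which no point of $A$ is reachable is at
most $(w/L)\sqrt{T/\mu(A)}$.
\end{lemma}

\begin{proof}
We first show how to sample using random cells. Let $e\ge0$ be a nonzero function
on $Y$. Give each $y$ the supply $e(y)\mu(y)/\|e\|_2$, and each cell the capacity
$w/|\cC|$. By Cauchy--Schwarz, the supply of any set $B$ is at most
$\sqrt{\mu(B)}\le\omega(B)$. This is the total capacity of the cells that meet
$B$. By max-flow min-cut, there is a flow $x(y,C)$ that sends the entire supply
of each $y$ to cells containing $y$, within the capacities.

Draw a uniform cell $C$ and output $y\in C$ with probability $x(y,C)|\cC|/w$.
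With the remaining probability, try again. One attempt outputs $y$ with
probability $e(y)\mu(y)/(w\|e\|_2)$. So the final output has density proportional
to $e$, and the expected number of cells drawn is $w\|e\|_2/\|e\|_1$.

Now take a uniform $s\in Y^T$ and an independent infinite sequence of uniform
cells. We generate a uniform $s'\in A$ one coordinate at a time. Given
$s'_1,\dots,s'_{j-1}$, let $f$ be the required conditional density of $s'_j$ with
respect to $\mu$, and put $e=\max(f-1,0)$. With probability $\min(1,f(s_j))$, set
$s'_j=s_j$. Otherwise sample $s'_j$ with density proportional to $e$, using the
next unused cells as above. The second case has probability $\|e\|_1$. Hence
$s'_j$ has density $f$, and the expected number of cells used at this step is
$w\|e\|_2\le w\|f-1\|_2$.

Let $M_j$ be the density of the first $j$ coordinates of a uniform point of $A$.
Under $\mu$, the $M_j$ form a martingale with $\|M_T\|_2^2=1/\mu(A)$. We have
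$f=M_j/M_{j-1}$, and the prefix has density $M_{j-1}$. Averaging over the prefix
and applying Jensen's inequality, step $j$ uses at most $w\|M_j-M_{j-1}\|_2$
cells in expectation. The martingale differences are orthogonal, so by
Cauchy--Schwarz the expected total is at most $w\sqrt{T/\mu(A)}$.

Let $\beta$ consist of the first $L$ cells. If at most $L$ cells are used, then
$s'$ is reachable from $(s,\beta)$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The layered graph}

We use the following standard fact. For every $\delta>0$ there is a $D$ such
that, on any number of vertices, one can construct in polynomial time a regular
multigraph of degree at most $D$ in which any two sets of density at least
$\delta/2$ are joined by an edge. It follows from explicit
expanders~\cite{Alo21} and the expander mixing lemma. For a bounded number of
vertices, take the complete graph with loops.

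\begin{lemma}\label{lem:layers}
For every $\delta\in(0,1/2)$ there is a constant $C_\delta$ with the following
property. Given $\cS$, integers $K\ge2$ and $R\ge1$, and a rational
$\alpha\in(0,1]$, put
\[
T=R\lceil\alpha^{-2}\rceil,\qquad
L=\bigl\lceil(2/\delta)^{3/2}w\sqrt T\bigr\rceil,\qquad
N=|Y|^T|\cC|^{L(K-1)}.
\]
One can construct a $(K,N)$-layered graph in time polynomial in $K,T,L,N$ such
that:
\begin{enumerate}
\item if $\cS$ has a $(p,\alpha)$-set with $\sqrt p/\alpha\ge C_\delta KR^2$, the
graph is $(R,\delta)$-splittable;
\item if $\cS$ is expanding, the graph is $\delta$-dispersing.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Reduction.}
Let $I_1$ be a single point and $I_{i+1}=I_i\times\cC^L$. Put an expander as
above on each $I_i$. Layer $i$ is $Y^T\times I_i$. There is an arc from $(s',x')$
in layer $i$ to $(s,(x,\beta))$ in layer $i+1$ if $x'$ is a neighbor of $x$ in
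$I_i$ and $s'$ is reachable from $(s,\beta)$. Reachability is a bipartite
matching problem.

We prove both properties with densities in place of cardinalities. Replacing each
vertex of layer $i$ by $|\cC|^{L(K-i)}$ copies with the same neighbors then makes
all layers have size $N$, and preserves both properties.

\step{Completeness}
Let $B$ be the $(p,\alpha)$-set. Write $b(\beta)$ for the number of cells of
$\beta$ that meet $B$. A random cell meets $B$ with probability at most
$\min(1,\alpha/w)$, so
\[
\lambda:=\E\,b(\beta)\le(2/\delta)^{3/2}\alpha\sqrt T+1=O_\delta(\sqrt R).
\]
Define $\Phi=0$ on $I_1$, and on $I_{i+1}$ define
\[
\Phi(x,\beta)=b(\beta)+\max\{\Phi(x'):x'\text{ is a neighbor of }x\}.
\]
Bound the maximum of $2^{\Phi(x')}$ by the sum over the neighbors. By regularity,
each layer multiplies $\E\,2^{\Phi}$ by at most
$D\,\E\,2^{b(\beta)}\le De^{\lambda}$. By Markov's inequality there is a number
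$\Phi_0=O_\delta(KR)$ such that, in every $I_i$,
\[
\Pr[\Phi>\Phi_0]\le\tfrac{\delta}{2}\,2^{-R}.
\]

Divide the $T$ coordinates into $R$ equal blocks. Let $h_j(s)$ count the
coordinates of block $j$ that lie in $B$. If $s'$ is reachable from $(s,\beta)$,
then $h_j(s')\le h_j(s)+b(\beta)$. So $h_j+\Phi$ never decreases along an arc.
For uniform $s$, the $h_j$ are independent and have the same binomial
distribution. Let $h^*$ be a median of it, and define
\[
g_j(s,x)=1\quad\Longleftrightarrow\quad h_j(s)+\Phi(x)\ge h^*.
\]
Then $g=(g_1,\dots,g_R)$ is monotone along arcs.

The variance of $h_j$ is at least $p/(3\alpha^2)$. By the Berry--Esseen theorem,
$h_j$ takes each value with probability $O(\alpha/\sqrt p)$. Fix $x$ with
$\Phi(x)\le\Phi_0$. The bits $g_j(s,x)$ are independent, and each equals $1$ with
probability between $1/2$ and
\[
\frac12+O\Bigl((\Phi_0+1)\frac{\alpha}{\sqrt p}\Bigr)\le\frac12+\frac{\delta}{8R},
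\]
provided $C_\delta$ is large. So each value of $g$ has conditional probability at
most $(1+\delta/2)2^{-R}$. Adding the indices with $\Phi>\Phi_0$ gives the bound
$(1+\delta)2^{-R}$.

\step{Soundness}
Let $A$ have density at least $\delta$ in layer $i$. Call $x'\in I_i$
\emph{heavy} if the section $\{s':(s',x')\in A\}$ has density at least
$\delta/2$. At least a $\delta/2$ fraction of $I_i$ is heavy. So the fraction of
$x\in I_i$ with no heavy neighbor is less than $\delta/2$.

For any other $x$, apply Lemma~\ref{lem:steer} to the section at a heavy
neighbor. By the choice of $L$, for all but a $\delta/2$ fraction of the pairs
$(s,\beta)$, the vertex $(s,(x,\beta))$ has a predecessor in $A$. Hence the
fraction of layer $i+1$ with no predecessor in $A$ is less than $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}

Add isolated vertices so that $G$ has $2^d$ vertices, where
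$d=\lceil\log n\rceil$. Let $\eta$ be the reciprocal of a large integer, chosen
in terms of $\epsilon$.

\step{First application}
Let $\delta_1$ be the square of a small rational, chosen in terms of $\eta$. Take
the system from Theorem~\ref{thm:base} and raise it to a constant power, so that
its YES parameters satisfy $\sqrt p/\alpha\ge2C_{\delta_1}$. Apply
Lemma~\ref{lem:layers} with $K=2$, $R=1$ and $\delta_1$. We obtain two layers
$V_1,V_2$ of size $2^{O(d^4)}$.

Define a new cover system $\cS_1$ on $V_1$. Its cells are the predecessor sets of
the vertices of $V_2$, with total weight $1/(1-\delta_1)$, and the set $V_1$
itself, with weight $\sqrt{\delta_1}$.

In the NO case, $\cS_1$ is expanding. Indeed, a nonempty set of density less than
$\delta_1$ has $\omega\ge\sqrt{\delta_1}$. Any larger set has successors forming
more than a $1-\delta_1$ fraction of $V_2$, so it has $\omega\ge1$.

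In the YES case, take $B=V_1\cap g^{-1}(1)$. Its density lies between
$(1-\delta_1)/2$ and $(1+\delta_1)/2$. Its successors lie in $g^{-1}(1)$, so
\[
\omega(B)\le\frac{1+\delta_1}{2(1-\delta_1)}+\sqrt{\delta_1}.
\]
For small $\delta_1$, this makes $B$ a $(2^{-1-\eta},2^{-1+\eta})$-set, and
$\cS_1$ has weight at most $2^\eta$.

\step{Second application}
Put
\[
t=\lceil4\log d\rceil/\eta,\qquad K=\lfloor2^{(1/2-2\eta)t}\rfloor,\qquad
R=\lceil3\log K\rceil.
\]
Apply Lemma~\ref{lem:layers} to $\cS_1^t$ with these $K,R$, with the given
$\delta$, and with $\alpha=2^{-(1-\eta)t}$. By Lemma~\ref{lem:power}, the NO case
gives a $\delta$-dispersing graph. In the YES case we have $p=2^{-(1+\eta)t}$.
Since $R=O(t)$, for large $d$ we get
\[
\sqrt p/\alpha\ge2^{\eta t/2}K\ge C_\delta KR^2.
\]
So the graph is $(R,\delta)$-splittable.

\step{Parameter analysis}
We have $T=O(t\,2^{2(1-\eta)t})$ and $L=O(\sqrt t\,2^t)$, so $T+KL=O(2^{2t})$.
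Since $d^4\le2^{\eta t}$,
\[
\log N=O\bigl((T+KL)\,t\,d^4\bigr)\le2^{(2+2\eta)t}.
\]
This is at most $K^{4+\epsilon}$ when $\eta$ is small and $d$ is large. Also
$N\ge2^T\ge2^K$ and $K\ge d$. Finally $2^t=d^{O(1)}$, so the construction takes
quasi-polynomial time. \qed

\section{Hardness of Cover Systems}\label{sec:base}

This section proves Theorem~\ref{thm:base}. Its notation is independent of the
scheduling sections. The vertex set of $G$ is $\{0,1\}^d$. Let $\F$ be the field
of size $q=2^\ell$ with $\ell$ even, so that $\F_4\subseteq\F$. Let
$\Tr:\F\to\F_2$ be the trace. In the end $q$ will be a large absolute constant.

\subsection{Encoding a coloring}

Let $V$ be the space of $2d\times d$ matrices over $\F$. We write $z=(M,M')$ for
its two $d\times d$ blocks. A random \emph{direction} is $a=uv^{\top}$, where the
vectors $u,v$ are uniform and independent. The \emph{line degree} of a polynomial
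$U$ on $V$ is the degree in $t$ of $U(z+tuv^\top)$, with the entries of $z,u,v$
treated as indeterminates. It is subadditive under products, and it does not
increase when rows are fixed to constants.

For $x\in\{0,1\}^j$ with $j\le d$, let $\Delta_x(M)$ be the determinant of the
leading $j\times j$ block of $M$ plus $\diag(1+x_1,\dots,1+x_j)$. The empty
determinant is $1$. A determinant is affine under rank-one updates, so
$\Delta_x$ has line degree at most $1$. For $x\in\{0,1\}^j$ with $j\le2d$, put
$\Delta_x(z)=\Delta_{x'}(M)\Delta_{x''}(M')$, where $x'$ consists of the first
$\min(j,d)$ bits of $x$ and $x''$ of the rest. This has line degree at most $2$.

Let $e_i\in\F^d$ be the unit vector with index $i$ modulo $d$. Row $i$ is
\emph{special} if it equals $be_i$ with $b\in\{0,1\}$. In that case, expanding
the determinant along its last row gives
\begin{equation}\label{eq:indicator}
\Delta_{(x,b')}(z)=\Delta_x(z)\cdot\mathbf 1[b=b']
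\qquad\text{for }x\in\{0,1\}^{i-1},\ b'\in\{0,1\}.
\end{equation}
A point is special if all its rows are, that is, if it has the form
$(\diag x,\diag y)$ with $x,y\in\{0,1\}^d$.

For row $i$, consider the following $d$ polynomials: the entries outside the
position of $e_i$, and $X^2+X$, where $X$ is the remaining entry. Call all these
polynomials $Z_1,\dots,Z_{2d^2}$. They vanish at special points.

\begin{lemma}\label{lem:zero}
If $U$ has line degree at most $5$ and vanishes at all special points, then
$U=\sum_jZ_jS_j$ for polynomials $S_j$ of line degree at most $13$.
\end{lemma}

\begin{proof}
For $x\in\{0,1\}^i$, let $z^x$ be $z$ with its first $i$ rows replaced by
$x_1e_1,\dots,x_ie_i$. Put
\[
U_i(z)=\sum_{x\in\{0,1\}^i}\Delta_x(z)\,U(z^x).
\]
Then $U_0=U$ and $U_{2d}=0$, and each $U_i$ has line degree at most $7$. By
\eqref{eq:indicator}, $U_{i-1}-U_i$ vanishes identically when row $i$ is set to
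$0$ or to $e_i$.

Expand $U_{i-1}-U_i$ as a polynomial in the entries of row $i$. Taking $u$
supported on row $i$ shows that its total degree in these entries is at most $7$.
Taking $u_i=0$ shows that each coefficient has line degree at most $7$. Now
divide by the $Z_j$ of row $i$. Each quotient is a combination of these
coefficients times monomials of degree at most $6$, so it has line degree at most
$13$. The remainder is affine in $X$ and vanishes at $X=0$ and $X=1$, so it is
zero. Sum over $i$.
\end{proof}

Let $E(z)=\sum_{(x,y)}\Delta_x(M)\Delta_y(M')$, where the sum is over the ordered
pairs that form edges of $G$. At special points, $E$ is the indicator of an edge.
Put $r=2d^2+2$. For $z\in V$ and $\xi\in\F^r$, define
\[
F(z,\xi)=E(z)\bigl((\xi_1+\xi_2)^3+1\bigr)+\sum_jZ_j(z)\,\xi_{j+2}.
\]

Suppose that $\chi:\{0,1\}^d\to\F_4$ is a proper coloring, and put
$P(M)=\sum_x\chi(x)\Delta_x(M)$. Nonzero elements of $\F_4$ have cube $1$. So
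Lemma~\ref{lem:zero} applies to $U=E\cdot((P(M)+P(M'))^3+1)$. We obtain the
\emph{honest table}
\[
\pi(z)=\bigl(P(M),P(M'),S_1(z),\dots,S_{2d^2}(z)\bigr)\in\F^r.
\]
Its coordinates have line degree at most $13$. It satisfies $F(z,\pi(z))=0$ and
$\pi_1(M,M')=\pi_2(M'',M)$ identically.

\subsection{Decoding a coloring}

Fix a set $H\subseteq\F$ of size $h=43$ containing $0$, and put
$H^*=H\setminus\{0\}$. A \emph{curve} is a polynomial map $\F\to\F^r$ of degree
at most $13$. A pair $(z,a)$ is \emph{good} for a table $\Lambda:V\to\F^r$ if
$t\mapsto\Lambda(z+ta)$ agrees with a curve on $H$. Otherwise it is \emph{bad}.

\begin{lemma}\label{lem:decode}
There is an absolute constant $\eta>0$ with the following property. Suppose that
$q\ge1/\eta$, and that for some table $\Lambda$ each of the following fails with
probability at most $\eta$, over uniform points and a random direction:
\[
\text{(i) $(z,a)$ is good;}\qquad
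\text{(ii) $F(z,\Lambda(z))=0$;}\qquad
\text{(iii) $\Lambda_1(M,M')=\Lambda_2(M'',M)$.}
\]
Then $G$ is $4$-colorable.
\end{lemma}

\begin{proof}
For a matrix $X\neq0$ and $t\ne0$, we have
$\E_{u,v}(-1)^{\Tr(tu^\top Xv)}=\Pr[Xv=0]\le1/q$. Condition the direction on any
event of probability at least $1-2\sqrt\eta$. The averaging operator
\[
(\cA f)(z)=\E_{a,\ t\in H^*}f(z+ta)
\]
is diagonal in the character basis, and its nontrivial eigenvalues have absolute
value at most $\lambda=O(\sqrt\eta)$. This holds for matrices with any number of
rows.

Let $\cG$ be the set of directions $a$ for which $(z,a)$ is bad for at most a
$\sqrt\eta$ fraction of $z$. It has probability at least $1-\sqrt\eta$. Until
further notice, directions are conditioned on $\cG$.

\step{Correcting the table}
Suppose that $\varepsilon\le\sqrt\eta$ and that, for every $a\in\cG$, at most an
$\varepsilon$ fraction of $z$ is bad. We change at most a $2\varepsilon$ fraction
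of the table so that the same holds with $\varepsilon/2$.

Let $\beta_a(z)$ indicate that $(z,a)$ is bad, and let $\beta=\E_a\beta_a$. If
$t\mapsto\Lambda(z+tb)$ agrees with a curve on $H^*$, let $\sigma(z,b)$ be the
value of that curve at $0$. Otherwise $\sigma(z,b)$ is undefined.

Suppose that $(z+ta,b)$ and $(z+tb,a)$ are good for all $t\in H^*$. On
$H^*\times H^*$, the function $\Lambda(z+ta+t'b)$ then agrees with a polynomial
of degree at most $13$ in each variable. Both $\sigma(z,a)$ and $\sigma(z,b)$
equal its value at $(0,0)$. For independent $a,b$, this happens with probability
at least $1-2h\,\cA\beta(z)$. Let $\Lambda^+(z)$ be a most likely defined value
of $\sigma(z,b)$, or $\Lambda(z)$ if there is none. It follows that
\[
\Pr_b[\sigma(z,b)=\Lambda^+(z)]\ge1-2h\,\cA\beta(z).
\]
If $\Lambda^+(z)\ne\Lambda(z)$, then $\beta(z)\ge1/2$. So the two tables differ
on at most a $2\varepsilon$ fraction of points.

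Fix $a\in\cG$. Suppose that $\cA\beta_a(z)<1/(4h^2)$, and that
$\cA\beta(z+ta)<1/(4h^2)$ for all $t\in H$. By a union bound, there is a $b$ such
that $\sigma(z+ta,b)=\Lambda^+(z+ta)$ for all $t\in H$, and $(z+t'b,a)$ is good
for all $t'\in H^*$. By interpolation, $t\mapsto\Lambda^+(z+ta)$ is then a fixed
linear combination of the maps $t\mapsto\Lambda(z+t'b+ta)$. Each of these agrees
with a curve on $H$, so $(z,a)$ is good for $\Lambda^+$.

Both $\beta$ and $\beta_a$ take values in $[0,1]$ and have mean at most
$\varepsilon$. For small $\eta$, Chebyshev's inequality shows that each of the
$h+1$ conditions above fails for at most a $64h^4\lambda^2\varepsilon$ fraction
of $z$. The total is at most $\varepsilon/2$, as claimed.

Since $V$ is finite, iterating this step ends with no bad pairs. We obtain a
table $\Lambda'$ that differs from $\Lambda$ on at most a $4\sqrt\eta$ fraction
of points, and for which every $(z,a)$ with $a\in\cG$ is good.

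\step{The identities hold everywhere}
Put $f(z)=F(z,\Lambda'(z))$. For $a\in\cG$, the map $t\mapsto f(z+ta)$ agrees on
$H$ with a polynomial of degree at most $2+3\cdot13=h-2$. So if $f(z)\ne0$, then
$f(z+ta)\neq0$ for some $t\in H^*$. If the support of $f$ has density $\rho$,
its indicator $\mathbf 1$ therefore satisfies
\[
\rho/h\le\langle\mathbf 1,\cA\mathbf 1\rangle\le\rho^2+\lambda\rho.
\]
Thus $\rho=0$ or $\rho\ge1/h-\lambda$. By (ii), $\rho=O(\sqrt\eta)$. So $f=0$
when $\eta$ is small.

The same argument applies to $\Lambda'_1(M,M')-\Lambda'_2(M'',M)$ on $3d\times d$
matrices. Here we condition a rank-one direction on the event that both induced
directions lie in $\cG$, which has probability at least $1-2\sqrt\eta$. So this
function also vanishes everywhere.

Consequently $\Lambda'_1(M,M')$ and $\Lambda'_2(M'',M)$ are the same function of
$M$ alone. Let $\chi(x)$ be its value at $\diag x$. For an edge $(x,y)$, the
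identity $f(\diag x,\diag y)=0$ gives $(\chi(x)+\chi(y))^3=1$. So
$\chi(x)+\chi(y)$ is a nonzero element of $\F_4$. Composing $\chi$ with an
$\F_2$-linear projection of $\F$ onto $\F_4$ gives a proper $4$-coloring.
\end{proof}

\subsection{Literals and checks}

Let $\cP$ be the $\F_2$-space of functions $\F^r\to\F_2$ that have degree at most
$2$ in the bits of their argument. For $\xi\in\F^r$, let $\ev_\xi\in\cP^*$ be
evaluation at $\xi$. A \emph{literal} is a pair $(z,\varphi)\in V\times\cP$. The
honest table gives the set
\[
A^*=\{(z,\varphi):\varphi(\pi(z))=0\},
\]
which has density $1/2$.

Let $\Gamma$ be the $\F_2$-span of the maps $t\mapsto\ev_{p(t)}$ from $\F$ to
$\cP^*$, where $p$ ranges over curves. We call its elements \emph{words}. Put
$k=197$. A tuple $\tau\in\F^k$ is \emph{determining} if no nonzero word vanishes
on all its entries. In the rest of this section, $o(1)$ tends to $0$ as
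$q\to\infty$, uniformly in $G$ and in all sets considered.

\begin{lemma}\label{lem:code}
There is $\zeta=o(1)$ such that every nonzero word vanishes on at most a $\zeta$
fraction of $\F$, and a uniform $\tau\in\F^k$ is determining with probability at
least $1-\zeta$.
\end{lemma}

\begin{proof}
We have
$\Tr(b\xi_i)\Tr(b'\xi_j)=\sum_{e<\ell}\Tr(b\,b'^{2^e}\xi_i\xi_j^{2^e})$. The trace
is invariant under squaring, so a term with exponent $e$ can be rewritten with
exponent $\ell-e$ by exchanging $i$ and $j$. Hence $\cP$ is spanned by $1$ and
the functions $\Tr(b\,\xi_i\xi_j^{2^e})$ with $b\in\F$ and $0\le e\le\ell/2$.

It follows that a word $\sum_{p\in S}\ev_{p(t)}$ vanishes at $t$ exactly when
$|S|$ is even and all the polynomials $\sum_{p\in S}p_i(t)p_j(t)^{2^e}$ with
$e\le\ell/2$ vanish at $t$. For a given $e$, these polynomials lie in
\[
W_e=\operatorname{span}_\F\{t^{m+2^em'}:0\le m,m'\le13\}.
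\]
This space has dimension at most $196$. Each nonzero member vanishes on at most a
fraction $\zeta_0=26/\sqrt q$ of $\F$, which gives the first claim.

Reveal the entries of $\tau$ one at a time. While the subspace of $W_e$ vanishing
on the revealed entries is nonzero, the next entry reduces its dimension except
with probability $\zeta_0$. A union bound over the entries and over $e$ gives the
second claim with $\zeta=k\ell\zeta_0$.
\end{proof}

A random \emph{check} is generated as follows. Choose $z\in V$, a direction $a$,
and $t_1,\dots,t_{3k}\in\F$ independently. Then choose
$(\varphi_1,\dots,\varphi_{3k})$ uniformly from the subspace of $\cP^{3k}$ on
which
\[
\sum_i\varphi_i(p(t_i))=0\quad\text{for every curve }p.
\]
The check contains the literals $(z+t_ia,\varphi_i)$. For a set $A$ of literals,
let $\val(A)$ be the probability that all literals of a check lie in $A$.

Put $p_0=2^{1-3k}=2^{-590}$. Then $\val(A^*)=p_0$. Indeed, the vector
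$(\varphi_i(\pi(z+t_ia)))_i$ has even weight, because $\pi$ is a curve on each
line. It is uniform among even-weight vectors, because it is linear in the
$\varphi_i$ and constants with even sum are admissible choices.

The next lemma says that, at density $1/2$, only hyperplanes match this value.

\begin{lemma}\label{lem:fourier}
Let $A$ be a set of literals of density $\rho$.
\begin{enumerate}
\item[(a)] $\val(A)\le\rho^{3k-1}+o(1)$.
\item[(b)] Suppose that $|\rho-1/2|=o(1)$ and $\val(A)\ge p_0-o(1)$. Then there
are nonzero $\psi_z\in\cP^*$ such that $A$ differs from
$\{(z,\varphi):\psi_z(\varphi)=0\}$ in an $o(1)$ fraction of literals. Moreover,
with probability $1-o(1)$ over $(z,a)$, the map $t\mapsto\psi_{z+ta}$ agrees with
a word on a $1-o(1)$ fraction of $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(z,a)$. Let $f_t$ be the indicator of the section of $A$ at $z+ta$, and
write $\hat f_t(\psi)=\E_\varphi f_t(\varphi)(-1)^{\psi(\varphi)}$. For a word
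$\gamma$, put
\[
m_\gamma=\E_t\hat f_t(\gamma(t)),\qquad
\theta=\max\bigl(0,\max_{\gamma\ne0}m_\gamma\bigr).
\]
Here $m_0$ is the density of $A$ along the line, and $\theta\le m_0$.

For determining $\tau$, let $u_\tau(\gamma)=\prod_{t\in\tau}\hat f_t(\gamma(t))$.
For other $\tau$, let $u_\tau=0$. Restriction to a determining tuple is
injective, so Parseval's identity gives $\sum_\gamma u_\tau(\gamma)^2\le1$. The
average $u=\E_\tau u_\tau$ therefore satisfies
\[
\sum_\gamma u(\gamma)^2\le1,\qquad|u(\gamma)-m_\gamma^k|\le\zeta.
\]

Split $t_1,\dots,t_{3k}$ into three independent $k$-tuples $\tau,\tau',\tau''$.
The admissible $(\varphi_i)$ form the annihilator of the restriction of $\Gamma$
to these points. If all three tuples are determining, Fourier expansion shows
that the check lies in $A$ with probability
$\sum_\gamma u_\tau(\gamma)u_{\tau'}(\gamma)u_{\tau''}(\gamma)$. So, given
$(z,a)$, the check lies in $A$ with probability at most
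$\sum_\gamma u(\gamma)^3+3\zeta$.

Let $J=\{\gamma\neq0:u(\gamma)>\zeta^{1/8}\}$, so that $|J|\le\zeta^{-1/4}$.
Nonzero words outside $J$ contribute at most $\zeta^{1/8}$ to the sum of cubes.
For $\gamma\in J$ we have $m_\gamma>0$, because $k$ is odd. By
Lemma~\ref{lem:code}, the words of $J\cup\{0\}$ take distinct values at all but a
$(|J|+1)^2\zeta$ fraction of $t$. By Jensen's inequality and Parseval's identity,
\[
\sum_{\gamma\in J}m_\gamma^2
\le\E_t\bigl[\hat f_t(0)-\hat f_t(0)^2\bigr]+|J|(|J|+1)^2\zeta
\le m_0(1-m_0)+o(1).
\]
Replacing $u(\gamma)^3$ by $m_\gamma^{3k}$ on $J\cup\{0\}$ costs at most
$3\zeta(|J|+1)=o(1)$. So the conditional probability is at most
\[
m_0^{3k}+m_0(1-m_0)\,\theta^{3k-2}+o(1).
\]

For a matrix $X\neq0$ we have $\Pr[u^\top Xv=0]\le2/q$, where $u,v$ are the
factors of a random direction. Expanding the section densities of $A$ in
characters of $V$ gives $\E_{z,a}(m_0-\rho)^2\le2/q$. Hence
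\begin{equation}\label{eq:val}
\val(A)\le\rho^{3k}+\rho(1-\rho)\,\E_{z,a}\theta^{3k-2}+o(1).
\end{equation}
Since $\theta\le m_0$, this proves (a).

For (b), note that if $\psi\ne0$, then $\hat f_t(\psi)$ equals $1/2$ minus the
density of the symmetric difference between the section and $\ker\psi$. In
particular $\theta\le1/2+\zeta$. By \eqref{eq:val}, $\theta=1/2-o(1)$ with
probability $1-o(1)$. On each such line there is a nonzero word $\gamma$ such
that, for all but an $o(1)$ fraction of $t$, we have $\gamma(t)\neq0$ and the
section at $z+ta$ is $o(1)$-close to $\ker\gamma(t)$.

Let $\psi_z$ be a nonzero functional whose kernel is closest to the section at
$z$. Distinct hyperplanes are at distance $1/2$, so $\gamma(t)=\psi_{z+ta}$ for
these $t$. Both conclusions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:base}}

\step{Three tests}
A test is a random set of literals. In the following definitions,
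$\varphi,\varphi'\in\cP$, $b\in\F$ and $\sigma\in\F_2$ are uniform and
independent, and so are the matrices.
\begin{enumerate}
\item Choose uniform $\F_2$-affine functions $f,f':\F^r\to\F_2$. Take
$(z,\varphi)$ and $(z,\varphi+ff')$.
\item Take $(z,\varphi)$ and $(z,\varphi+\Tr(bF(z,\cdot)))$. The added function
lies in $\cP$ because squaring is $\F_2$-linear.
\item With $z=(M,M')$ and $z'=(M'',M)$, take the four literals
\[
(z,\varphi),\quad(z,\varphi+\Tr(b\xi_1)+\sigma),\quad
(z',\varphi'),\quad(z',\varphi'+\Tr(b\xi_2)+\sigma).
\]
\end{enumerate}
Let $\miss_j(A)$ be the probability that test $j$ is disjoint from $A$. Each
literal in a test is uniform. So changing an $o(1)$ fraction of the literals in
$A$ changes $\miss_j(A)$ by $o(1)$.

Suppose that $A=\{(z,\varphi):\psi_z(\varphi)=0\}$ with all $\psi_z$ nonzero.
Then $\miss_1(A)=\frac12\Pr[\psi_z(ff')=0]$. The bilinear form $\psi_z(ff')$ is
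symmetric, and it is nonzero because such products span $\cP$. If it has rank
$j$, it vanishes with probability $1/2+2^{-j-1}$.

If the rank is $1$, then $\psi_z(ff')=l(f)l(f')$ for a nonzero linear functional
$l$. The identity $f\cdot f=f\cdot1$ forces $l(1)=1$. So $l$ is an evaluation,
and hence so is $\psi_z$. Conversely, evaluations give rank $1$. Thus
\begin{equation}\label{eq:test1}
\miss_1(A)\le\tfrac38-\tfrac1{16}\Pr_z[\psi_z\text{ is not an evaluation}].
\end{equation}
If $\psi_z=\ev_{\Lambda(z)}$ for all $z$, then $\miss_1(A)=3/8$, and direct
calculation gives
\begin{equation}\label{eq:test23}
\miss_2(A)+\miss_3(A)=\tfrac58-\tfrac14\Pr[F(z,\Lambda(z))\ne0]
-\tfrac1{16}\Pr[\Lambda_1(M,M')\ne\Lambda_2(M'',M)].
\end{equation}

\step{Four quantities}
Let $Y$ be the set of checks, with repetitions so that the uniform measure $\mu$
is their distribution. For nonempty $B\subseteq Y$, let $A$ be the set of
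literals that occur in checks of $B$, and let $\rho(A)$ be its density. Note that
$\mu(B)\le\val(A)$. Define
\begin{align*}
g_1&=\frac{\mu(B)+p_0}{2\sqrt{p_0}}-\sqrt{\mu(B)},&
g_2&=\rho(A)-\tfrac12,\\
g_3&=\tfrac38-\miss_1(A),&
g_4&=\tfrac58-\miss_2(A)-\miss_3(A).
\end{align*}
Always $g_1\ge0$, with equality exactly when $\mu(B)=p_0$.

Let $\Omega\subseteq\mathbb R^4$ be the set of limits of $(g_1,\dots,g_4)$ along
sequences in which $q\to\infty$, the graphs $G$ are not $4$-colorable, and the
nonempty sets $B$ are arbitrary. This set is compact. We claim that every vector
in $\Omega$ is nonzero and has a positive first nonzero coordinate. Fix such a
sequence and its limit.
\begin{itemize}
\item If $g_1\to0$, then $\val(A)\ge p_0-o(1)$. Lemma~\ref{lem:fourier}(a) gives
$\lim g_2\ge0$.
\item If also $g_2\to0$, then Lemma~\ref{lem:fourier}(b) applies, and
\eqref{eq:test1} gives $\lim g_3\ge0$.
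\item If also $g_3\to0$, then by \eqref{eq:test1} there is a table $\Lambda$ with
$\psi_z=\ev_{\Lambda(z)}$ for a $1-o(1)$ fraction of $z$. Then \eqref{eq:test23}
gives $\lim g_4\ge0$.
\end{itemize}

Suppose finally that $g_4\to0$ too. Conditions (ii) and (iii) of
Lemma~\ref{lem:decode} then fail with probability $o(1)$. For (i), consider a
line on which $\ev_{\Lambda(z+ta)}$ agrees with a word $\sum_{p\in S}\ev_{p(t)}$
for most $t$. Applying both sides to linear functions shows that $\Lambda(z+ta)$
agrees with the curve $\sum_{p\in S}p(t)$ for those $t$. So, on average over
lines, $\Lambda$ is $o(1)$-close to a curve. Given $a$ and the line, each of the
$43$ points $z+ta$ with $t\in H$ is uniform on it. Hence (i) also fails with
probability $o(1)$. Lemma~\ref{lem:decode} now makes $G$ $4$-colorable, a
contradiction. This proves the claim.

\step{Choosing weights}
For any compact set of vectors whose first nonzero coordinates exist and are
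positive, some linear form with positive coefficients is positive on the whole
set. This follows by induction on the dimension. First choose the later
coefficients for the vectors with first coordinate $0$. By compactness, they also
work for vectors whose first coordinate is small. A large first coefficient then
handles the remaining vectors.

Applying this to $\Omega$, we obtain positive rationals $w_2,w_3,w_4,c_0$ and a
fixed field size $q$ such that
\begin{equation}\label{eq:weights}
g_1+w_2g_2+w_3g_3+w_4g_4\ge c_0
\end{equation}
for every graph that is not $4$-colorable and every nonempty $B$. (Otherwise
violations with $q\to\infty$ and small $c_0$ would have a limit in $\Omega$.)
Since $g_1\ge0$, we may scale $w_2,w_3,w_4,c_0$ down by a common factor. We may
therefore assume that
\[
w_1:=\tfrac12\sqrt{p_0}-\tfrac12w_2-\tfrac58w_3-\tfrac{11}8w_4-c_0>0.
\]
All these numbers are absolute constants, and $\sqrt{p_0}=2^{-295}$ is rational.

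\step{Reduction}
For a set $S$ of literals, let $C(S)\subseteq Y$ be the set of checks that
contain a literal of $S$. It meets $B$ exactly when $S$ meets $A$. The cover
system on $Y$ has the following cells, with the given total weights:
\begin{itemize}
\item a uniform singleton, with weight $1/(2\sqrt{p_0})$;
\item the set $Y$, with weight $w_1$;
\item $C(S)$ for a single uniform literal $S$, with weight $w_2$;
\item $C(S)$ for $S$ drawn from tests 1, 2 and 3, with weights $w_3$, $w_4$ and
$w_4$.
\end{itemize}
For nonempty $B$, adding up the weights gives
\[
\omega(B)=\sqrt{\mu(B)}+g_1+w_2g_2+w_3g_3+w_4g_4-c_0.
\]
We have $|V|=2^{O(d^2)}$ and $|\cP|=2^{O(d^4)}$, and there are $2^{O(d^2)}$
curves. So the system can be written down in time $2^{O(d^4)}$.

\step{Completeness}
If $G$ is $4$-colorable, let $B$ consist of the checks whose literals all lie in
$A^*$. Then $\mu(B)=p_0$ and $A\subseteq A^*$. Hence $g_1=0$ and
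$g_2,g_3,g_4\le0$. So $B$ is a $(p_0,\alpha_0)$-set with
$\alpha_0=\sqrt{p_0}-c_0$.

\step{Soundness}
If $G$ is not $4$-colorable, then \eqref{eq:weights} gives
$\omega(B)\ge\sqrt{\mu(B)}$ for every nonempty $B$. The inequality is trivial for
the empty set, so the system is expanding. \qed

\end{document}
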